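# Szegő asymptotics across the edge of the droplet: fixed neighbourhoods, exponentially small errors, and disconnected droplets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the reproducing kernel of the polynomials of degree $<n$ in $L^2(\mathbb C,e^{-nQ})$ when both points lie in a fixed neighbourhood of the closure of a regular component of the complement of the droplet. The expansion holds to all orders, requires no separation of the points, and has an exponentially small error after optimal truncation. The droplet may be disconnected.

## 1. Introduction

Write $dA=\pi^{-1}\,d\mathrm{Area}$ and $\Delta=\partial\bar\partial$. Let $Q:\mathbb C\to\mathbb R\cup\{+\infty\}$ be lower semicontinuous and finite on a set of positive capacity, with $\liminf_{z\to\infty}Q(z)/\log|z|^2>1$. Let $\mathbf K_n$ be the reproducing kernel of the polynomials of degree $<n$ in $L^2(e^{-nQ}dA)$, and put
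$$K_n(z,w)=\mathbf K_n(z,w)e^{-n(Q(z)+Q(w))/2}.$$
Let $\sigma$ be the equilibrium measure of $Q$. Its support $S$ is the droplet.

Suppose for the moment that $S$ is connected and has a regular outer boundary $\partial U$, near which $Q$ is real-analytic and strictly subharmonic. Let $\phi$ be the normalized conformal map of the exterior domain $U$ onto $\{|z|>1\}$. Let $\mathscr Q,\mathscr H$ be holomorphic in $U$ and real at $\infty$, with real parts $Q$ and $\log\sqrt{\Delta Q}$ on $\partial U$. Define $\varepsilon_n(z,w)$ by
$$\mathbf K_n(z,w)=\sqrt{\frac n{2\pi}}\,\big(\phi(z)\overline{\phi(w)}\big)^n e^{\frac n2(\mathscr Q(z)+\overline{\mathscr Q(w)})+\frac12(\mathscr H(z)+\overline{\mathscr H(w)})}\,\frac{\sqrt{\phi'(z)}\,\overline{\sqrt{\phi'(w)}}}{\phi(z)\overline{\phi(w)}-1}\,(1+\varepsilon_n).\tag{1}$$
The main theorem of Ameur and Cronvall [AC, Theorem 1.3] states that $\varepsilon_n=O(n^{-\beta})$ for every $\beta<1/4$. It requires that $z,w$ be within $M\sqrt{\log\log n/n}$ of $U$, and that $|\phi(z)\overline{\phi(w)}-1|\ge\eta$ for a fixed $\eta>0$.

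**Best previous results.** For general potentials, the other strongest results I know are the following.

* Hedenmalm and Wennman proved the error-function scaling limit at the edge [HW1]; see [MMO] for a version on slowly growing microscopic windows. They also expanded the normalized kernel to all orders when one point is fixed in a simply connected $U$ and the other lies in a shrinking neighbourhood of $U$ [HW2].
* Hedenmalm [He] expanded the orthogonal polynomials for a simply connected droplet with error $O(e^{-c\sqrt n})$, up to distance $\asymp n^{-1/4}$ inside the droplet.
* Cronvall and Wennman [CW] proved the leading microscopic edge limit for disconnected droplets.

Asymptotics in a fixed neighbourhood were known in special models, such as the Ginibre and elliptic Ginibre ensembles [Te, AC, ADM]. Long-range correlations for disconnected droplets were known for radial [ACC] and lemniscate [BY] potentials. Outposts, which we exclude, are studied in [AJ].

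**What is new.** For general potentials, Theorem 1 gives all of the following at once.

1. The shrinking neighbourhood of $U$ becomes a fixed one.
2. The separation condition disappears, so microscopic, mesoscopic and macroscopic distances are covered uniformly.
3. The error $O(n^{-\beta})$ becomes a complete expansion with error $O(e^{-cn})$.
4. The domain $U$ may be multiply connected, and bounded or unbounded. This answers the question in [AC, §6.6] about correlations between different boundary components.

The proof does not use orthogonal polynomials or Laplacian growth. We compose the Bergman kernel of a collar around $\partial U$ with a Szegő projection, and show that the defect is a small holomorphic kernel on a fixed collar. This is modelled on the Kerzman–Stein method [KS]. The almost periodic Hardy spaces go back to Widom [Wi], and appear for radial potentials in [ACC].

## 2. Results

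### Hypotheses

Let $\check Q(z)=\int\log|z-\zeta|^2d\sigma(\zeta)+\text{const}$ be the obstacle function. Thus $\check Q\le Q$ quasi-everywhere, with equality quasi-everywhere on $S$ [ST]. Let $U$ be any component of $\hat{\mathbb C}\setminus S$, and put $\Gamma=\partial U$. We assume:

* **(H1)** $\Gamma$ consists of disjoint nonsingular real-analytic Jordan curves $\Gamma_1,\dots,\Gamma_d$, and $S\cup U$ is a neighbourhood of $\Gamma$.
* **(H2)** $Q$ is real-analytic with $\Delta Q>0$ near $\Gamma$.
* **(H3)** $Q>\check Q$ on $U\setminus\{\infty\}$.

For $d=1$ and $\infty\in U$ this is the setting of [AC]. The last part of (H1), that no hole touches $\Gamma$, is used there tacitly in §3.2.

It is standard that $\check Q$ is $C^{1,1}$ near $\Gamma$ and that $\check Q|_U$ has a harmonic continuation $V$ across $\Gamma$. Hence $Q-V$ and its gradient vanish on $\Gamma$; compare [AC, §1.2 and Lemma 3.4].

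### The Szegő kernel

Let $D_l$ be the component of $\hat{\mathbb C}\setminus U$ bounded by $\Gamma_l$, numbered so that $D_1,\dots,D_{d-1}$ are bounded. Fix finite points $p_l$ in the interior of $D_l$. For $l<d$ let $\theta_l(n)$ be the fractional part of $n\sigma(D_l)$. For $\theta\in[0,1]^{d-1}$ put
$$\omega_\theta(z)=\prod_{l<d}\Big|\frac{z-p_d}{z-p_l}\Big|^{2\theta_l}.$$
The harmonic function $\frac12(nV+\log\omega_{\theta(n)})$ has all its conjugate periods in $2\pi\mathbb Z$. So there is a zero-free holomorphic function $E_n$ on a fixed neighbourhood of $\overline U\setminus\{\infty\}$ with
$$|E_n|^2=\omega_{\theta(n)}e^{nV}.$$
If $\infty\in U$, we normalize it by $E_n(z)\sim e_nz^n$ with $e_n>0$. We study
$$k_n(z,w)=\frac{\mathbf K_n(z,w)}{\sqrt{2\pi n}\,E_n(z)\overline{E_n(w)}}.$$

Let $H^2$ be the Hardy space of $U$, with functions required to vanish at $\infty$ if $\infty\in U$. Let $\Pi_\theta(z,w)$ be its reproducing kernel for the measure
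$$d\nu_\theta=\omega_\theta\,(\Delta Q)^{-1/2}|dz|\quad\text{on }\Gamma.$$
In the situation of (1) we have $\omega=1$, $E_n=\phi^ne^{n\mathscr Q/2}$, and $k_n=\Pi\cdot(1+\varepsilon_n)$.

### Collar coordinates

Parametrize $\Gamma$ by $\gamma:\Sigma=\bigsqcup_l\mathbb R/L_l\mathbb Z\to\Gamma$, with $U$ on the left and $|\gamma'|^2\Delta Q(\gamma)=1$. For small $a$, the map $\gamma$ extends conformally to the union of cylinders $\Sigma_a=\{|\operatorname{Im}x|<a\}$. We identify $\Sigma_a$ with its image, so that $\operatorname{Im}x>0$ corresponds to $U$, and we put $U_a=U\cup\Sigma_a$.

A function that is holomorphic in $(z,\bar w)$ near $\Gamma\times\Gamma$ is also regarded as a holomorphic function of
$$x=\gamma^{-1}(z),\qquad y=\overline{\gamma^{-1}(w)},$$
and keeps its name. We write $|x-y|$ for the distance in a cylinder, and set it to $\infty$ between different cylinders. The *polarization* of a real-analytic function $f$ is the holomorphic function $f(x,y)$, defined near the diagonal of $\Sigma\times\Sigma$, with $f(x,\bar x)=f(\gamma(x))$.

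Let $R$ be the polarization of $Q-V$. By the choice of $\gamma$, we have $R(x,\bar x)=2(\operatorname{Im}x)^2+O(|\operatorname{Im}x|^3)$. Therefore
$$R=t^2,\qquad t(x,y)=\frac{x-y}{i\sqrt2}\,\big(1+O(x-y)\big),\tag{2}$$
with $t$ holomorphic. For $Q=|z|^2$ one has $t^2=z\bar w-1-\log(z\bar w)$.

### Symbols

Let $\Theta$ be the closure of $\{\theta(n):n\ge1\}$. It is a single point if $d=1$. A sequence $(u_n)_{n\ge n_0}$ of functions on a set $X$ is a **symbol** if there are a constant $M$ and functions $u^{(j)}_\theta$, continuous in $\theta\in\Theta$ for the supremum norm on $X$, such that for all $j,N\ge0$ and $n\geq n_0$,
$$\|u^{(j)}_\theta\|\le M^{j+1}j!,\qquad\Big\|u_n-\sum_{j<N}n^{-j}u^{(j)}_{\theta(n)}\Big\|\le M^{N+1}N!\,n^{-N}.\tag{3}$$
**Taking $N=\lfloor n/(eM)\rfloor$ gives an error $O(e^{-cn})$.** We call $u^{(0)}$ the leading term.

By recurrence of torus rotations, every point of $\Theta$ is a subsequential limit of $\theta(n)$. Hence the coefficients are unique, and they are holomorphic wherever the $u_n$ are. Also, a sequence that is a symbol on each of finitely many sets is a symbol on their union.

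### The main theorem

**Theorem 1.** *Assume (H1)–(H3). For every sufficiently small $r>0$ there is $\delta>0$ such that, with $\mathcal N=\{x,y\in\Sigma_{2\delta}:|x-y|<r\}$, the following hold.*

*(a) On $(U_\delta\times U_\delta)\setminus\mathcal N$, the kernel $k_n$ is a symbol whose leading term is $\Pi_\theta$, analytically continued.*

*(b) On $\mathcal N$,*
$$k_n=\sqrt{\frac n{8\pi}}\;\beta_n\,e^{nt^2}\operatorname{erfc}(\sqrt n\,t)+q_n,\tag{4}$$
*where $\beta_n$ and $q_n$ are holomorphic symbols. The leading term $\beta^{(0)}_\theta$ is the polarization of $\Delta Q/\omega_\theta$, and*
$$q^{(0)}_\theta=\Pi_\theta-\frac{\beta_\theta^{(0)}}{2\sqrt2\,\pi t}.$$

For $Q=|z|^2$, formula (4) is Temme's uniform expansion of the incomplete gamma function [Te]. For general $Q$ and $z=w$, it gives the edge density to all orders.

**Corollary 2 (the Szegő curve of a general potential).** *Uniformly on $\mathcal N\cap\{t\ne0\}$,*
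$$k_n=\Pi_{\theta(n)}+\mathbf 1_{\{\operatorname{Re}t<0\}}\sqrt{\frac n{2\pi}}\,\beta_ne^{nt^2}+O\big(n^{-1}|t|^{-3}\big).\tag{5}$$
*At a fixed point of this set, $k_n-\Pi_{\theta(n)}\to0$ if and only if $|\arg t|<3\pi/4$.*

**Corollary 3 (sharp form of the Ameur–Cronvall theorem).** *Let $d=1$ and $\infty\in U$. There are $c,C,n_0>0$ such that, for all $n\ge n_0$ and all $\eta\in(0,1]$,*
$$|\varepsilon_n(z,w)|\le\frac{C}{n\eta^2}$$
*whenever $z,w$ are within distance $c\eta$ of $U$ and $|\phi(z)\overline{\phi(w)}-1|\ge\eta$. For every such $Q$, the width $c\eta$ and the error bound are optimal up to constants.*

**Corollary 4 (several boundary components).** *Uniformly for distinct $z,w\in\Gamma$, with $\theta=\theta(n)$ and $g_n=E_n/|E_n|$,*
$$K_n(z,w)=g_n(z)\overline{g_n(w)}\sqrt{2\pi n\,\omega_\theta(z)\omega_\theta(w)}\;\Pi_\theta(z,w)+O\big(n^{-1/2}|z-w|^{-3}\big).$$

**Corollary 5 (orthogonal polynomials).** *Let $\infty\in U$, and let $\pi_{n-1}$ be the monic orthogonal polynomial of degree $n-1$ in $L^2(e^{-nQ}dA)$. Then $e_n\pi_{n-1}/E_n$ is a symbol on $U_\delta$ with leading term $\lambda_\theta/\mu_\theta$, where*
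$$\lambda_\theta(z)=\lim_{w\to\infty}\bar w\,\Pi_\theta(z,w),\qquad\mu_\theta=\lim_{z\to\infty}z\lambda_\theta(z).$$
*If $d=1$, the zeros of $\pi_{n-1}$ stay a fixed positive distance from $U$ for large $n$.*

## 3. Preliminaries

From now on $n$ is large, and $c,C>0$ denote constants independent of $n$. We usually omit the indices $n$ and $\theta=\theta(n)$.

Fix a thin collar $A=\Sigma_{a_0}$. We choose it so that, near its closure, $\gamma$ is conformal, (H2) holds, $E$ is defined, $\check Q=Q$ where $\operatorname{Im}x\le0$, and
$$(\operatorname{Im}x)^2\le (Q-V)(\gamma(x))\le4(\operatorname{Im}x)^2.$$
In particular,
$$e^{nQ(z)/2}\le C|E(z)|\,e^{2n(\operatorname{Im}x)^2}\quad\text{on }A.\tag{6}$$
Let $m(x,y)$ be the polarization of $\omega|\gamma'|^2$, and put $m(x)=m(x,x)$. We may assume that $m(x)$ is holomorphic and zero-free on $A$. We have
$$d\nu=m(x)\,dx,\qquad\beta^{(0)}(x,x)\,m(x)=1.\tag{7}$$
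For $X\subset U_{a_0}$ put
$$\langle f,g\rangle_X=\sqrt{2\pi n}\int_Xf\bar g\,|E|^2e^{-nQ}dA,$$
with norm $\|\cdot\|_X$. The norm of $L^2(e^{-nQ}dA)$ is written $\|\cdot\|_{nQ}$.

We use two standard estimates. First, for $z$ in a compact subset of $A$ and $u$ holomorphic on the disc below,
$$|u(z)|^2e^{-nQ(z)}\le Cn\int_{|\zeta-z|<n^{-1/2}}|u|^2e^{-nQ}dA.\tag{8}$$
The second is Hörmander's estimate [Hö, §4.2]. Let $\psi$ be subharmonic on an open set $\Omega$, let $g\in C_c^\infty(\Omega)$, and suppose $\psi$ is smooth with $\Delta\psi>0$ near $\operatorname{supp}g$. Then $\bar\partial u=g$ has a solution with
$$\int_\Omega|u|^2e^{-\psi}dA\le\int_\Omega\frac{|g|^2}{\Delta\psi}e^{-\psi}dA.\tag{9}$$

### 3.1. Operations on symbols

Definition (3) makes sense in any Banach space. Symbols are preserved by sums and by bounded linear maps, such as integration over a fixed contour. They are preserved by products because $j!(N-j)!\le N!$. An $O(e^{-cn})$ sequence is a symbol with zero coefficients, because $e^{-cn}\le N!(cn)^{-N}$.

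**Lemma 6.** *(i) If $H_n$ is a symbol in a Banach algebra and $H^{(0)}=0$, then $\sum_{j\ge1}H_n^j$ is a symbol with leading term $0$.*

*(ii) Let $\varphi(p,s)=s^2/2+O(s^3)$ be holomorphic in $|s|<2\rho$, with $|\varphi-s^2/2|\le|s|^2/4$ for all values of a parameter $p$. Let $u_n(p,s)$ be a symbol, holomorphic in $|s|<2\rho$. Then*
$$\sqrt{\frac n{2\pi}}\int_{-\rho}^\rho e^{-n\varphi(p,s)}u_n(p,s)\,ds$$
*is a symbol with leading term $u^{(0)}(p,0)$.*

*Proof.* (i) Adjoin a unit. Put $X^{(0)}=1$ and $X^{(j)}=\sum_{i=1}^jH^{(i)}X^{(j-i)}$. If $M_1$ satisfies $\sum_{i\ge1}M^{i+1}M_1^{-i}\le1$, induction gives $\|X^{(j)}\|\le M_1^jj!$. For $N\ge1$,
$$1-(1-H_n)\sum_{j<N}n^{-j}X^{(j)}=\sum_{j<N}n^{-j}\Big(H_n-\sum_{i<N-j}n^{-i}H^{(i)}\Big)X^{(j)}.$$
The right side has norm at most $C^{N+1}N!n^{-N}$. Now multiply by $(1-H_n)^{-1}$, which is uniformly bounded because $\|H_n\|=O(1/n)$.

(ii) The function $\sqrt{2\varphi}$ is a holomorphic coordinate on a disc whose radius is independent of $p$. By Cauchy's theorem we may therefore assume $\varphi=s^2/2$, after decreasing $\rho$ and making an error $O(e^{-cn})$. If $u=\sum a_js^j$ is bounded by $1$ in $|s|<2\rho$, then for all real $s$,
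$$\Big|\mathbf 1_{[-\rho,\rho]}(s)u(s)-\sum_{j<2N}a_js^j\Big|\le2|s/\rho|^{2N}.$$
The $2N$-th moment of $\sqrt{n/2\pi}\,e^{-ns^2/2}ds$ is at most $2^NN!n^{-N}$. So the integral, viewed as a functional on bounded holomorphic functions, is a symbol with leading term $u\mapsto u(0)$. The product rule finishes the proof. ∎

### 3.2. Continuation of the Szegő kernel

We also write $\Pi$ for the orthogonal projection of $L^2(\nu)$ onto $H^2$. A contour $\{\operatorname{Im}\xi=s\}$ always runs through all $d$ cylinders, in the direction of increasing $\operatorname{Re}\xi$.

**Lemma 7.** *The kernel $\Pi(x,y)$ continues meromorphically to $\Sigma_{a_0}^2$. Its only singularity is a simple pole along $x=y$, with polar part $\big(2\pi i\,m(y)(y-x)\big)^{-1}$. Off the pole it is continuous in $\theta$, locally uniformly. If $f$ is holomorphic on $A$, then $\Pi f$ extends holomorphically to $U_{a_0}$, and*
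$$\int_{\operatorname{Im}\xi=s}\Pi(x,\xi)f(\xi)m(\xi)\,d\xi=\begin{cases}\Pi f(x),&s<\operatorname{Im}x,\\ \Pi f(x)-f(x),&s>\operatorname{Im}x.\end{cases}\tag{10}$$

*Proof.* The Cauchy integral defines a bounded projection $\mathsf C$ of $L^2(\nu)$ onto $H^2$. Its kernel with respect to $\nu$ is
$$\mathsf C(x,y)=\frac{\gamma'(y)}{2\pi i\,m(y)(\gamma(y)-\gamma(x))}.$$
By the Plemelj formula, $\mathsf A=\mathsf C-\mathsf C^*$ has kernel $\mathsf C(x,y)-\overline{\mathsf C(\bar y,\bar x)}$. The poles cancel, so this kernel is holomorphic on $\Sigma_{a_0}^2$.

From $\Pi\mathsf C=\mathsf C$ and $\Pi\mathsf C^*=\Pi$ we get the Kerzman–Stein identity $\Pi(I+\mathsf A)=\mathsf C$. Since $\mathsf A$ is skew-adjoint, $I+\mathsf A$ is invertible, so $\Pi$ is norm-continuous in $\theta$. Taking adjoints gives $\Pi=\mathsf C-\mathsf A+\mathsf A\Pi$. Hence
$$\Pi-\mathsf C=-\Pi\mathsf A=-\mathsf C\mathsf A+\mathsf A^2-\mathsf A\Pi\mathsf A.$$
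Each term on the right has a holomorphic kernel on $\Sigma_{a_0}^2$, continuous in $\theta$. For $\mathsf C\mathsf A$ this follows by moving the contour of the Cauchy integral downwards. This proves the claims about the kernel, and (10) follows from the residue theorem. ∎

### 3.3. The Bergman kernel of the collar

The one deep result we quote is the analytic Bergman kernel expansion of Rouby–Sjöstrand–Vũ Ngọc [RSV] and Deleporte [De]. We use it in the following form.

**Theorem** [DHS, Theorem 1.1]. *Let $Q$ be real-analytic and strictly subharmonic on an open set $\Omega\ni z_0$, with polarization $Q(z,w)$. There are neighbourhoods $W'\Subset W\Subset\Omega$ of $z_0$ and a realization $b_n(z,w)$ of a classical analytic symbol on $W\times W$ with the following property. If $L(z,w)=nb_n(z,w)e^{nQ(z,w)}$, then for every $u$ holomorphic on $W$,*
$$\Big\|u-\int_WL(\cdot,w)u(w)e^{-nQ(w)}dA(w)\Big\|_{L^2(W',e^{-nQ})}\le Ce^{-cn}\|u\|_{L^2(W,e^{-nQ})}.$$

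Here $b_n=\sum_{j\le n/(eC)}n^{-j}b^{(j)}$, where $b^{(j)}$ is holomorphic in $(z,\bar w)$ and $|b^{(j)}|\le C^{j+1}j^j$. Such a sum satisfies (3). The leading term $b^{(0)}$ is the polarization of $\Delta Q$ [BBS].

Let $B$ be the reproducing kernel of the holomorphic functions on $A$ for the inner product $\langle\cdot,\cdot\rangle_A$.

**Lemma 8.** *(i) There is $\rho_0\in(0,a_0/2)$ such that, for $x,y\in\Sigma_{\rho_0}$ with $|x-y|<\rho_0$,*
$$B(x,y)=\sqrt{\frac n{2\pi}}\,\beta_n(x,y)\,e^{nR(x,y)},$$
*where $\beta_n$ is a symbol with the leading term $\beta^{(0)}$ of Theorem 1.*

*(ii) For every $\rho>0$ there is $\epsilon\in(0,\rho)$ such that, uniformly for $y\in\Sigma_\epsilon$,*
$$\|B(\cdot,y)\|_{\{x\in A:\,|x-y|\ge\rho\}}+\sup_{x\in\Sigma_\epsilon,\ |x-y|\ge\rho}|B(x,y)|=O(e^{-cn}).$$

*Proof.* The function $\mathbf B(z,w)=\sqrt{2\pi n}\,E(z)\overline{E(w)}B(z,w)$ is the Bergman kernel of $A$ for the weight $e^{-nQ}$. Apply the quoted theorem at $z_0\in\Gamma$, in a disc $\Omega\subset A$ so small that
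$$Q(z)+Q(w)-2\operatorname{Re}Q(z,w)\asymp|z-w|^2.\tag{11}$$
Take a neighbourhood $W''\Subset W'$ of $z_0$, and $\chi\in C_c^\infty(W)$ equal to $1$ on $W'$. For $w\in W''$ put $g_w=\overline{L(w,\cdot)}$. By the theorem, (8) and (11), every $u$ in the Bergman space of $A$ satisfies
$$u(w)=\int_Au\,\overline{\chi g_w}\,e^{-nQ}dA+O(e^{-cn+nQ(w)/2})\|u\|_{nQ}.$$
By (9) and (11), the distance from $\chi g_w$ to that space is $O(e^{-cn+nQ(w)/2})$. Consequently, in $L^2(A,e^{-nQ}dA)$,
$$\|\mathbf B(\cdot,w)-\chi g_w\|_{nQ}=O(e^{-cn+nQ(w)/2}).\tag{12}$$

By (8), it follows that $\mathbf B(z,w)=L(z,w)+O(e^{-cn+n(Q(z)+Q(w))/2})$ on $W''\times W''$. If $|z-w|$ is small enough, (11) then gives $n^{-1}e^{-nQ(z,w)}\mathbf B=b_n+O(e^{-cn})$. Polarizing $|E|^2=\omega e^{nV}$ and covering $\Gamma$ by finitely many sets $W''$ proves (i).

By (11) and (12), the norm of $\mathbf B(\cdot,w)$ outside a disc of fixed radius about $w$ is $O(e^{-cn+nQ(w)/2})$. Here $c$ depends on the radius, but not on $w$ near $\Gamma$. Estimate (8) gives the corresponding pointwise bound. By (6), passing from $\mathbf B$ to $B$ costs at most a factor $Ce^{4n\epsilon^2}$. This proves (ii) for small $\epsilon$. ∎

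## 4. An approximate kernel

For $x,y\in\Sigma_{a_0}$ define
$$F(x,y)=\int_{\operatorname{Im}\xi=s}B(x,\xi)\,\Pi(\xi,y)\,m(\xi)\,d\xi,\qquad\operatorname{Im}y<s<a_0.\tag{13}$$
This does not depend on $s$. The function $F_w=F(\cdot,y)$ belongs to the Bergman space of $A$ and depends holomorphically on $y$.

The function $k_z=k(\cdot,z)$ lies both in that space and in $H^2$. If $w\in U\cap A$, we may take $s=0$, and the reproducing properties of $B$ and $\Pi$ give
$$\langle F_w,k_z\rangle_A=\int_\Gamma\Pi(\cdot,w)\overline{k_z}\,d\nu=k(z,w).$$
By analytic continuation in $y$, we obtain the exact identity
$$k(z,w)=\langle F_w,k_z\rangle_A\qquad(z,w\in A).\tag{14}$$

Fix $r<\rho_0/20$ so small that, for $x\in\Sigma_r$ and $|\xi-x|<10r$, the function $\beta^{(0)}(x,\xi)$ is bounded away from zero and $v(\xi)=-it(x,\xi)$ satisfies
$$|\sqrt2\,v'(\xi)-1|\le\tfrac1{10}.$$
This is possible by (2). On this disc $v$ is then injective, $R(x,\xi)=-v(\xi)^2$, and
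$$|\sqrt2\,v(\xi)-(\xi-x)|\le\tfrac1{10}|\xi-x|,\qquad\big|R(x,\xi)+\tfrac12(\xi-x)^2\big|\le\tfrac14|\xi-x|^2.\tag{15}$$
Next, by Lemma 8(ii), fix $a\in(0,r/10)$ such that
$$B(x,\xi)=O(e^{-cn})\quad\text{for }x,\xi\in\Sigma_{3a},\ |x-\xi|\ge r/4.\tag{16}$$

**Lemma 9.** *The following hold for $x,y\in\Sigma_a$.*

*(i) For each $\kappa>0$, $F$ is a symbol with leading term $\Pi$ on $\{|x-y|\ge r\}\cup\{\operatorname{Im}(x-y)\ge\kappa\}$.*

*(ii) On $\{|x-y|<r\}$, the difference $F-\sqrt{n/8\pi}\,\beta_ne^{nt^2}\operatorname{erfc}(\sqrt n\,t)$ is a symbol with leading term $q^{(0)}$.*

*Proof.* Start from (13) with $s=2a$.

(i) Replace the part $|\operatorname{Re}(\xi-x)|\le r/4$ of the contour by the segment $x+[-r/4,r/4]$ and two vertical segments. The pole $y$ lies in another cylinder, or satisfies $|\operatorname{Re}(x-y)|>r/2$, or lies at least $\kappa$ below $x$. In each case it is not crossed, and it stays a fixed distance from the new contour.

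Put $\rho=\min(\kappa,r)/4$. By (15), (16) and Lemma 8(i),
$$F(x,y)=\sqrt{\frac n{2\pi}}\int_{-\rho}^\rho e^{nR(x,x+s)}\beta_n(x,x+s)\Pi(x+s,y)m(x+s)\,ds+O(e^{-cn}).$$
Now apply Lemma 6(ii) and (7).

(ii) By (16), with error $O(e^{-cn})$ we may discard the contour outside $|\operatorname{Re}(\xi-x)|\le2r$ and add two vertical segments. We obtain a path from $x-2r$ to $x+2r$ that passes above $y$. As in [Te], we split off the pole:
$$\beta_n(x,\xi)\Pi(\xi,y)m(\xi)=\frac{\beta_n(x,y)}{2\pi i}\,\frac{v'(\xi)}{v(y)-v(\xi)}+u_n(x,y,\xi).$$
The residues at $\xi=y$ agree by Lemma 7, so $u_n$ is holomorphic for $|\xi-x|\le5r$. It is a symbol on the circle $|\xi-x|=5r$, and hence on $|\xi-x|<4r$ by Cauchy's formula.

In the integral of $u_n$, straighten the path and apply Lemma 6(ii). The result is a symbol with leading term
$$u^{(0)}(x,y,x)=\Pi(x,y)-\frac{\beta^{(0)}(x,y)}{2\sqrt2\,\pi\,t(x,y)}=q^{(0)}(x,y).$$

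The polar term contributes
$$\sqrt{\frac n{2\pi}}\,\beta_n(x,y)\cdot\frac1{2\pi i}\int\frac{e^{-nv^2}}{v_0-v}\,dv,\qquad v_0=-it(x,y).$$
By (15), the endpoints of this path satisfy $\sqrt2|v|\ge1.8r$ and lie within angle $\pi/8$ of the real axis, while $\sqrt2|v_0|\le1.1r$. So we may prolong the path radially to infinity, with error $O(e^{-cn})$. The prolonged path passes above $v_0$. The last factor is therefore the analytic continuation, from $\operatorname{Re}t>0$, of
$$\frac1{2\pi}\int_{\mathbb R}\frac{e^{-nv^2}}{t-iv}\,dv=\frac12e^{nt^2}\operatorname{erfc}(\sqrt n\,t).\qquad∎$$

## 5. Proof of Theorem 1

**Proposition 10.** *There is $\delta\in(0,a/4)$ such that $k-F$ is a symbol on $\Sigma_{4\delta}^2$ with leading term $0$.*

*Proof.* Put $G_w=\Pi F_w$ and $D_w=F_w-G_w$, and write $G,D$ for the corresponding kernels.

**Step 1: $D$ is a symbol on all of $\Sigma_{a/2}^2$, with leading term $0$.** By (10), for $x,y\in\Sigma_{a/2}$,
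$$D(x,y)=-\int_{\operatorname{Im}\xi=3a/4}\Pi(x,\xi)F(\xi,y)m(\xi)\,d\xi.$$
On this contour $\operatorname{Im}(\xi-x)>a/4$ and $\operatorname{Im}(\xi-y)>a/4$. So $D$ is a symbol by Lemma 9(i), even though $F$ is exponentially large on part of $\Sigma_{a/2}^2$.

The leading term is the same integral with $\Pi(\xi,y)$ in place of $F(\xi,y)$. For $\operatorname{Im}x>0>\operatorname{Im}y$, moving the contour down to $\Sigma$ shows that it equals $\big((I-\Pi)\Pi(\cdot,y)\big)(x)=0$. By analytic continuation it vanishes identically.

**Step 2: comparison with the polynomial kernel.** Put $\tau=a/16$, and let $\epsilon$ be given by Lemma 8(ii) for $\rho=\tau/4$. We claim that there is $c_1>0$ such that, uniformly for $y\in\Sigma_{\epsilon/4}$,
$$\|F_w\|_{A\setminus\Sigma_{\tau/2}}+\|G_w\|_{U_\tau\setminus\Sigma_{\tau/2}}=O(e^{-c_1n}).\tag{17}$$

For $F_w$, take $s=\epsilon/2$ in (13) and use Lemma 8(ii). On $\Sigma_\tau\setminus\Sigma_{\tau/2}$ the bound for $G_w=F_w-D_w$ follows, because $D$ is bounded and $Q-V\ge\tau^2/4$ there.

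On $\{\operatorname{Im}x=\tau\}$ the function $G_w$ is uniformly bounded, by Step 1 and Lemma 9(i). By the maximum principle it is uniformly bounded on $U\setminus\Sigma_\tau$. Finally, (H3), lower semicontinuity and the growth condition give
$$\int_{U\setminus\Sigma_\tau}e^{-n(Q-V)}dA=O(e^{-cn}).$$
This proves (17).

Let $\chi$ be a smooth cutoff supported in $U_\tau$ and equal to $1$ on $U_{\tau/2}$. Near the support of $\bar\partial\chi$ we have $\check Q=Q$. Apply (9) on $\mathbb C$ with $\psi=n\check Q$. By (17), there is a solution of $\bar\partial u=EG_w\bar\partial\chi$ with
$$\|u\|_{nQ}^2\le\int_{\mathbb C}|u|^2e^{-n\check Q}dA=O(e^{-2c_1n}).$$
The function $P=\chi EG_w-u$ is entire. Near infinity $u$ is holomorphic and $e^{-n\check Q}\asymp|z|^{-2n}$, so $u=O(|z|^{n-2})$. Also $\chi EG_w=O(|z|^{n-1})$. Thus $P$ is a polynomial of degree $<n$, and by (17),
$$\|P-\mathbf 1_{\Sigma_\tau}EG_w\|_{nQ}=O(e^{-c_1n}).\tag{18}$$

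Now choose $\delta>0$ with $4\delta\le\epsilon/4$ and $64\delta^2<c_1$, and let $z,w\in\Sigma_{4\delta}$. By (8) and (6),
$$\frac{\|\mathbf K_n(\cdot,z)\|_{nQ}}{|E(z)|}+\|k_z\|_A\le C\sqrt n\,e^{c_1n/2},\qquad\frac{|u(z)|}{|E(z)|}\le C\sqrt n\,e^{-c_1n/2}.$$
Write the reproducing formula for $P$ at $z$, divide by $E(z)$, and use (18). This gives
$$G(z,w)=\langle G_w,k_z\rangle_{\Sigma_\tau}+O(e^{-cn}).$$
Likewise, (14) and (17) give $k(z,w)=\langle F_w,k_z\rangle_{\Sigma_\tau}+O(e^{-cn})$. Subtracting, we get
$$k(z,w)=G(z,w)+\langle D_w,k_z\rangle_{\Sigma_\tau}+O(e^{-cn}).\tag{19}$$

**Step 3: an integral equation on $\Gamma$.** In collar coordinates,
$$\langle D_w,k_z\rangle_{\Sigma_\tau}=\sqrt{\frac{2n}\pi}\int_{-\tau}^\tau\!\int_\Sigma k(x,p-is)\,D(p+is,y)\,\big(me^{-nR}\big)(p+is,p-is)\,dp\,ds.$$
For fixed $s$ the integrand is holomorphic and periodic in $p$. So we may replace $p$ by $p+is$, and then $s$ by $s/2$. The result is exactly
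$$(k*H)(x,y):=\int_\Sigma k(x,p)H(p,y)\,dp,$$
where
$$H(p,y)=\sqrt{\frac n{2\pi}}\int_{-2\tau}^{2\tau}D(p+is,y)\,m(p+is,p)\,e^{-nR(p+is,p)}\,ds.$$
If $p\in\Sigma_{a/4}$ and $|s|<4\tau$, then $p+is\in\Sigma_{a/2}$. By Step 1, (15) and Lemma 6(ii), $H$ is a holomorphic symbol on $\Sigma_{a/4}^2$ with leading term $0$.

**Step 4: solving the equation.** The bounded holomorphic kernels on $\Sigma_{a/4}^2$ form a Banach algebra under $*$, after rescaling the supremum norm. By Lemma 6(i), $J=H+H*H+\cdots$ is a symbol there with leading term $0$.

Equation (19) reads $k-k*H=G+O(e^{-cn})$ on $\Sigma_{4\delta}^2$. Multiplying on the right by $1+J$ gives $k=G+G*J+O(e^{-cn})$, that is,
$$k-F=-D-D*J+F*J+O(e^{-cn}).$$
The first two terms are symbols with leading term $0$. For the third, move the contour:
$$(F*J)(x,y)=\int_{\operatorname{Im}p=-\tau}F(x,p)J(p,y)\,dp.$$
Here $\operatorname{Im}(x-p)>\tau/2$. By Lemma 9(i), this term is also a symbol with leading term $0$. ∎

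*Proof of Theorem 1.* Part (b) follows from Proposition 10 and Lemma 9(ii).

For (a), Proposition 10 and Lemma 9(i) show that $k$ is a symbol with leading term $\Pi$ on
$$\Sigma_{4\delta}^2\cap\big(\{|x-y|\ge r\}\cup\{\operatorname{Im}(x-y)\ge\delta\}\big).$$
Note that $\operatorname{Im}(x-y)=\operatorname{Im}\gamma^{-1}(z)+\operatorname{Im}\gamma^{-1}(w)$. So this set contains every pair in $U_\delta^2\setminus\mathcal N$ with both points in $\Sigma_{4\delta}$. It also contains $\Gamma'\times(U_\delta\cap\Sigma_{4\delta})$, where $\Gamma'=\gamma(\{\operatorname{Im}x=2\delta\})$.

If $z$ or $w$ lies in $U\setminus\Sigma_{3\delta}$, represent $k$ by Cauchy's formula over $\Gamma'$ in that variable, or in both, using Hermitian symmetry. These integrals preserve symbols, and $\Pi$ satisfies the same formulas. This proves (a). ∎

When $\infty\in U$, the decay of the Cauchy kernel gives in addition
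$$|k-\Pi|\le\frac{C}{n(1+|z|)(1+|w|)}\quad\text{on }U_\delta^2\setminus\mathcal N.\tag{20}$$

## 6. Proofs of the corollaries

**Corollary 2.** The classical expansion of erfc in the right half-plane and the identity $\operatorname{erfc}\zeta=2-\operatorname{erfc}(-\zeta)$ give, uniformly for $\zeta\ne0$,
$$e^{\zeta^2}\operatorname{erfc}\zeta=2e^{\zeta^2}\mathbf 1_{\{\operatorname{Re}\zeta<0\}}+\frac1{\sqrt\pi\,\zeta}+O(|\zeta|^{-3}).$$
Inserting this in (4) proves (5). If $|\arg t|<3\pi/4$, the middle term of (5) is absent or tends to zero. Otherwise its modulus is at least $c\sqrt n$. ∎

**Corollaries 3 and 4.** Suppose $(x,y)\in\mathcal N$, $x\neq y$, and $\operatorname{Im}(x-y)\ge-|x-y|/10$. Then (15) gives $\operatorname{Re}t\ge-|t|/4$. The middle term of (5) is therefore $O(\sqrt n\,e^{-n|t|^2/2})=O(n^{-1}|t|^{-3})$, and so
$$k-\Pi=O(n^{-1}|x-y|^{-3}).\tag{21}$$
On $\Gamma$ the coordinates $x,y$ are real and $|E|^2e^{-nQ}=\omega$. Thus (21) and Theorem 1(a) give Corollary 4.

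Now let $d=1$ and $\infty\in U$. On $\mathcal N$ we have $\phi(z)\overline{\phi(w)}=\phi(\gamma(x))/\phi(\gamma(y))$, and hence
$$|\phi(z)\overline{\phi(w)}-1|\asymp|x-y|\asymp|\Pi|^{-1}.$$
If the constant $c$ in Corollary 3 is small, its hypotheses imply $\operatorname{Im}(x-y)\ge-|x-y|/10$. Then (21) gives the asserted bound on $\mathcal N$. Off $\mathcal N$, use (20) and the lower bound $|\Pi|\ge c(1+|z|)^{-1}(1+|w|)^{-1}$.

For optimality, keep the next term $-1/(2\sqrt\pi\zeta^3)$ in the expansion of erfc. It gives $\varepsilon_n\sim-1/(2nt^2)$ for $z,w\in\Gamma$ with $t\to0$ and $n|t|^2\to\infty$. Also, if $z=w\in S$ is at distance $\asymp\eta$ from $\Gamma$, with $\eta$ small and fixed, then $t<0$ and $|\varepsilon_n|\to\infty$ by (5). ∎

**Corollary 5.** Put $\lambda_n(z)=\lim_{w\to\infty}\bar w\,k_n(z,w)$ and $\mu_n=\lim_{z\to\infty}z\lambda_n(z)$. These are given by contour integrals over a fixed large circle. By Theorem 1(a) they are symbols, with leading terms $\lambda_\theta$ and $\mu_\theta$.

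We have $\mu_\theta>0$, since it is the squared norm of the nonzero functional $f\mapsto\lim_{z\to\infty}zf(z)$ on $H^2$. By Lemma 6(i), $1/\mu_n$ is a symbol. Expanding $\mathbf K_n$ in orthogonal polynomials gives $e_n\pi_{n-1}/E_n=\lambda_n/\mu_n$, which proves the first claim.

If $d=1$, then $\phi\lambda_\theta$ is a nonzero constant times $e^{\mathscr H/2}\sqrt{\phi'}$, which is bounded away from zero on $U_\delta$. By (20), $\phi\lambda_n=\phi\lambda_\theta+O(1/n)$ there. So $\pi_{n-1}$ has no zeros in $U_\delta$ for large $n$. ∎
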